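\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\B{\mathbb{B}}
\def\SS{\mathbb{S}^{d-1}}
\def\cH{\mathcal{H}}
\def\cC{\mathcal{C}}
\def\cS{\mathcal{S}}
\def\ind{\mathbf{1}}
\def\eps{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{The local limit of internal DLA}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In internal diffusion limited aggregation, random walks leave a source in $\Z^d$ in turn and stop on the first vacant site they meet. The cluster is known to be a ball up to an error which is at most logarithmic in its radius. We show that its boundary has a limit at the scale of the lattice, in every direction and every dimension $d\ge2$. When the walks are driven by fixed stacks of instructions and the source is sent to infinity, the differences between absorption times converge almost surely, in all directions at once and at a polynomial rate. In each direction, the order of absorption and the aggregation tree converge too. For $d\ge3$, the delay of a site with respect to the ball is given, up to a polynomially small error, by a stationary field with Gaussian tails. For $d=2$, the limiting interface is rough, with Gaussian increments of order $\sqrt{\log(\mathrm{distance})}$.
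\end{abstract}
\maketitle

\section{Introduction}

Internal diffusion limited aggregation (internal DLA) was proposed by Meakin and Deutch \cite{MD}, who asked how smooth a surface formed by diffusing particles can be. This paper describes that surface at the scale of the lattice.

We use the construction of Diaconis and Fulton \cite{DF}. Each site $x\in\Z^d$, $d\ge2$, carries a stack of \emph{instructions} $\xi(x,1),\xi(x,2),\ldots$, each of which is a uniformly chosen neighbor of $x$. All instructions are independent. \emph{Explorers} are released one after the other from a source $z$. An explorer standing on a vacant site settles there for ever. On an occupied site, it reads the first unread instruction of the stack and jumps as told. Explorers thus perform simple random walks, and all sources are coupled through the stacks.

Let $\|\cdot\|$ be the Euclidean norm and $\omega$ the volume of the unit ball. We measure time by the radius: $A^z_t$ is the set of sites occupied by the first $N(t)=\lfloor\omega t^d\rfloor$ explorers, and the \emph{absorption time} of $x$ is
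\begin{equation}
T_z(x)=\min\{t\ge0: x\in A^z_t\}.
\end{equation}
The \emph{parent} of $x\ne z$ is the site from which the explorer settled on $x$ made its last jump. Joining each site to its parent gives the internal DLA tree.

Lawler, Bramson and Griffeath \cite{LBG} proved that the cluster is asymptotically a ball, and Lawler \cite{Law} gave a subdiffusive error bound. Asselah and Gaudilli\`ere \cite{AG1,AG2} and, independently, Jerison, Levine and Sheffield \cite{JLS1,JLS2} showed that the delay $T_z(x)-\|x-z\|$ is $O(\log\|x-z\|)$ for $d=2$ and $O(\sqrt{\log\|x-z\|})$ for $d\ge3$. We determine what this delay is. We look near the origin and move the source away. The outward normal of the ball at the origin is then $\theta(z)=-z/\|z\|$. Here is the main result.

\begin{theorem}\label{thm-main}
Almost surely, for every $\theta\in\SS$ and all $x,y\in\Z^d$, the following limits exist as $\|z\|\to\infty$ with $\theta(z)\to\theta$:
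\begin{align}
\beta_\theta(x,y)&=\lim\big(T_z(y)-T_z(x)\big)&&\text{when } d\ge2,\\
L_\theta(x)&=\lim\big(T_z(x)-\|x-z\|\big)&&\text{when } d\ge3.
\end{align}
They are H\"older continuous in $\theta$. Moreover, for each $x\in\Z^d$ and $\gamma>0$ there is $C$ such that for $n\ge1$, with probability at least $1-Cn^{-\gamma}$, all pairs $(z,\theta)$ with $\|z\|\ge n$ and $\|\theta(z)-\theta\|\le n^{-2/3}$ satisfy
\begin{equation}\label{rate}
|T_z(x)-T_z(0)-\beta_\theta(0,x)|\le n^{-1/16}
\quad\text{and, if } d\ge3,\quad
\big|T_z(0)-\|z\|-L_\theta(0)\big|\le n^{-1/16}.
\end{equation}
\end{theorem}

Translating the stacks translates these limits. Hence $\beta_\theta$ is a stationary cocycle and $L_\theta$ is a stationary field. Both are mixing, being factors of independent variables. For $d\ge3$ we have
\begin{equation}\label{coboundary}
\beta_\theta(x,y)=\theta\cdot(y-x)+L_\theta(y)-L_\theta(x),
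\end{equation}
and we set $A_{\theta,s}=\{y\in\Z^d:\theta\cdot y+L_\theta(y)\le s\}$. The next result says that the cluster itself converges.

\begin{theorem}\label{thm-local}
Let $W\subset\Z^d$ be finite. In \eqref{loc1} and \eqref{loc2}, $z\neq0$ and $\theta$ are any pair with $\|\theta(z)-\theta\|\le\|z\|^{-2/3}$, and $C$ depends only on $W$ and $d$.

{\rm(i)} Let $d\ge2$. For each $\theta$, almost surely, the order in which the sites of $W$ are absorbed, and their parents, are eventually constant as $\|z\|\to\infty$ with $\theta(z)\to\theta$. In particular the tree converges locally to a stationary spanning forest. Also,
\begin{equation}\label{loc1}
P\big(A^z_{T_z(0)}\cap W\ne\{y\in W:\beta_\theta(0,y)\le0\}\big)\le C\|z\|^{-1/17}.
\end{equation}

{\rm(ii)} Let $d\ge3$. The law of $L_\theta(0)$ has no atom, and $P(|L_\theta(0)|>s)\le Ce^{-cs^2}$ for some $c>0$, uniformly in $\theta$. For every $t\ge0$,
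\begin{equation}\label{loc2}
P\big(A^z_t\cap W\ne A_{\theta,t-\|z\|}\cap W\big)\le C\|z\|^{-1/17}.
\end{equation}
Finally, almost surely, all but finitely many $x\in\Z^d$ satisfy
\begin{equation}\label{global}
\big|T_0(x)-\|x\|-L_{x/\|x\|}(x)\big|\le\|x\|^{-1/16}.
\end{equation}
\end{theorem}

Thus, for $d\geq3$, the $\sqrt{\log}$ error in the shape theorem becomes a polynomially small one once the sphere is corrected by $L$. It follows that local features of the surface, such as the number of boundary sites or of isolated holes, obey a law of large numbers.

\begin{corollary}\label{cor-lln}
Let $d\ge3$, let $W$ be finite, and let $F$ be a function on the subsets of $W$ with $F(\varnothing)=F(W)=0$. As $t\to\infty$, in probability,
\[
\frac1{t^{d-1}}\sum_{x\in\Z^d}F\big((A^0_t-x)\cap W\big)\longrightarrow\int_{\SS}\int_\R E\big[F(A_{\theta,s}\cap W)\big]\,ds\,d\theta .
\]
\end{corollary}

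In the plane no stationary field satisfies \eqref{coboundary}, because the limiting interface is rough.

\begin{theorem}\label{thm-plane}
Let $d=2$. For every $\theta$, as $\|x\|\to\infty$ and $\|z\|\to\infty$ respectively,
\begin{equation}
\frac{\beta_\theta(0,x)-\theta\cdot x}{\sqrt{\log\|x\|}}\stackrel{\rm law}{\longrightarrow}\mathcal N\Big(0,\frac1\pi\Big)
\qquad\text{and}\qquad
\frac{T_z(0)-\|z\|}{\sqrt{\log\|z\|}}\stackrel{\rm law}{\longrightarrow}\mathcal N\Big(0,\frac1{2\pi}\Big).
\end{equation}
The second variable is asymptotically independent of the stacks, and hence of $\beta$.
\end{theorem}

\begin{remark}
Earlier work deals mostly with the worst site of the boundary or with macroscopic averages. For $d\ge3$, the order $\sqrt{\log}$ of the worst inner error is sharp \cite{AG3}. Averages converge to a variant of the Gaussian free field \cite{JLS3}, whose covariance predicts the constants of Theorem~\ref{thm-plane}. On cylinders, see \cite{BSY} for averages and \cite{LS} for the time needed to forget the initial profile. Fluctuations in a fixed direction were raised as an open problem in \cite{JLS2}, and one-sided tail bounds for them were obtained in \cite{AG3}. Chenavier, Coupier and Rousselle \cite{CCR} built a forest from sources placed on a line, with the aim of approximating the tree. To our knowledge, no local limit of the cluster or of the tree was known in any dimension $d\ge2$.

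The function $\beta_\theta$ is the analogue of a Busemann function in first-passage percolation \cite{New}. In last-passage percolation such functions jump in exceptional directions \cite{JRS}, whereas here they are continuous. We do not identify the law of the limit in closed form, and our exponents are not optimized.
\end{remark}

The proof has two main steps. The first shows that, near a flat piece of boundary, a cluster is almost determined by the stacks and by one real number. For a finite configuration $\eta\in\N^{\Z^d}$ of explorers, released in some fixed order, let $A(\eta)$ be the cluster and $u_\eta(x)$ the number of instructions read at $x$. We call $u_\eta$ the \emph{odometer}. We write $B(x,r)$ for the open Euclidean ball and $\B(x,r)=B(x,r)\cap\Z^d$.

Fix a direction $\theta$ and a scale $\ell$. Define the depth $\rho$ and the Poisson kernel $p$ of the half-space by
\begin{equation}
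\rho(x)=-\theta\cdot x,\qquad p(x)=\frac{2\rho(x)}{d\omega\|x\|^d},\qquad p(0)=0.
\end{equation}
Fix once and for all a smooth $\chi_0:\R_+\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\chi(x)=\chi_0(\|x\|/\ell)$ and
\begin{equation}
\cC f(x)=\frac1{2d}\sum_{y\sim x}\big(\chi(y)-\chi(x)\big)f(y).
\end{equation}

\begin{definition}
Let $\eta$ vanish on $\B(0,3\ell)$. Its \emph{height} is
\begin{equation}
\cH(\eta)=\sum_xu_\eta(x)\,\cC p(x)-\int_{\R^d}\chi\,p^+ .
\end{equation}
We say that $\eta$ is \emph{$K$-flat} if for all $x\in\B(0,3\ell)$,
\begin{equation}\label{flat}
\rho(x)\ge K\Rightarrow x\in A(\eta),\qquad \rho(x)\le-K\Rightarrow x\notin A(\eta),\qquad \big|u_\eta(x)-d\,\rho^+(x)^2\big|\le K\ell .
\end{equation}
\end{definition}

\begin{lemma}\label{lem-compare}
There are $c,\ell_0>0$, depending only on $d$, with the following property. Let $\ell\ge\ell_0$ and $(\log\ell)^2\le K\le\ell^{1/20}$, and let $\eta,\eta'$ be deterministic finite configurations vanishing on $\B(0,3\ell)$. Outside an event of probability $e^{-cK}$, if both are $K$-flat, then
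\begin{equation}
\cH(\eta)\ge\cH(\eta')+K^4\ell^{-1/4}\quad\Longrightarrow\quad u_\eta\ge u_{\eta'}\ \text{ on }\B(0,\ell^{1/2}).
\end{equation}
\end{lemma}

\begin{remark}
Two flat odometers are of order $\ell^2$ but differ by only $K\ell$. Since they read the same stacks, most of the noise cancels in their difference, which is then nearly harmonic and hence nearly proportional to the depth. This gives the desired sign outside a thin slab. A discrepancy of the wrong sign would have to travel along the slab as a random walk, which is very unlikely. Passing from an approximate ordering to an exact one is an idea from the theory of free boundaries, see Caffarelli \cite{Caf}. The lemma makes no reference to a point source, and Proposition~\ref{prop-univ} deduces that every flat cluster has the same local structure.
\end{remark}

The second step shows that, for a point source, the height is the time up to a random shift. It uses the Poisson kernel martingale of \cite{JLS1,JLS2}, cut off near its pole. We set $h(n)=(\log n)^2$ and $J_z=[\|z\|-3h(\|z\|),\|z\|+3h(\|z\|)]$.

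\begin{lemma}\label{lem-height}
There is $C_1\ge2$, depending only on $d$, such that the following holds with $K(n)=(\log n)^{C_1}$. Let $n=\|z\|$, $\ell_0\le\ell\le n^{1/3}$ and $\|\theta(z)-\theta\|\le\ell^{-2}$. There is a random variable $\tau_z=\tau_z(\ell)$ such that for every $\gamma$, with probability at least $1-C_\gamma n^{-\gamma}$, for all $t\in J_z$ the configuration $N(t)\ind_z$ is $K(n)$-flat and
\begin{equation}\label{height}
\big|\cH(N(t)\ind_z)-(t-n+\tau_z)\big|\le K(n)\,\ell^{-1/2},\qquad|\tau_z|\le K(n)\,\ell^{1-d/2}.
\end{equation}
\end{lemma}

The last bound is small only for $d\ge3$, which is the source of the difference between the plane and higher dimensions.

Section~\ref{sec-pre} collects the tools. Lemmas~\ref{lem-compare} and~\ref{lem-height} are proved in Sections~\ref{sec-compare} and~\ref{sec-height}. We construct the limit in Section~\ref{sec-limit} and treat the plane in Section~\ref{sec-plane}. The Appendix contains the proofs of an a priori estimate on the odometer and of Corollary~\ref{cor-lln}.

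\section{Prerequisites}\label{sec-pre}

\subsection{Notation}
Constants $c,C$ depend only on $d$ unless stated otherwise. Given a large parameter $n$, an event holds \emph{with overwhelming probability} (w.o.p.) if, for every $\gamma$, it fails with probability at most $C_\gamma n^{-\gamma}$, uniformly in the other parameters. Polynomially many such events hold simultaneously w.o.p. We write $O^*(a)$ for a quantity bounded in absolute value by $a(\log n)^C$.

The outer boundary of $\Lambda\subset\Z^d$ is $\partial\Lambda$, and $u^z_t$ is the odometer of $N(t)\ind_z$. We keep $\nabla$ for the usual gradient, and set
\[
\Delta f(x)=\frac1{2d}\sum_{y\sim x}\big(f(y)-f(x)\big),\qquad \osc f(x)=\max_{y\sim x}|f(y)-f(x)| .
\]
Let $\Gamma(f,f')(x)$ be the covariance of $f(\xi(x,1))$ and $f'(\xi(x,1))$, and $\Gamma f=\Gamma(f,f)\le(\osc f)^2$. The function $\cC f$ is supported in $\{\ell-1\le\|x\|\le2\ell+1\}$, and
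\begin{equation}\label{commutator}
\Delta(\chi f)=\chi\Delta f+\cC f,\qquad|\cC f|\le C\big(\ell^{-2}|f|+\ell^{-1}\osc f\big).
\end{equation}
For the inequality, write $f(y)=f(x)+(f(y)-f(x))$ in the definition of $\cC f$ and use $|\Delta\chi|\le C\ell^{-2}$.

\subsection{On the least action principle}
For an integer-valued $v\ge0$, let $I_v(x)$ be the number of pairs $(y,j)$ with $j\le v(y)$ and $\xi(y,j)=x$. It is nondecreasing in $v$. Counting arrivals and departures gives
\begin{equation}\label{balance}
\eta+I_{u_\eta}-u_\eta=\ind_{A(\eta)} .
\end{equation}
A site $x$ with $\eta(x)=0$ is occupied if and only if $I_{u_\eta}(x)\ge1$, and $u_\eta$ vanishes off $A(\eta)$. The following is a local form of a standard principle, see \cite{FL}.

\begin{lemma}\label{lem-lap}
Let $\Lambda$ be finite and $v:\Lambda\cup\partial\Lambda\to\N$. If $\eta+I_v-v\le1$ on $\Lambda$ and $v\ge u_\eta$ on $\partial\Lambda$, then $v\ge u_\eta$ on $\Lambda$.
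\end{lemma}

\begin{proof}
Otherwise, consider the first moment when an explorer is about to read the instruction $\xi(x,v(x)+1)$ at some $x\in\Lambda$. The current odometer $u$ satisfies $u\le v$ on $\Lambda\cup\partial\Lambda$ and $u(x)=v(x)$. At least two explorers stand on $x$. Hence $2\le(\eta+I_u-u)(x)\le(\eta+I_v-v)(x)\le1$, which is absurd.
\end{proof}

\subsection{On martingales read from the stacks}
For $f:\Z^d\to\R$, set
\[
M_\eta(f)=\sum_x\sum_{j\le u_\eta(x)}\big(f(\xi(x,j))-f(x)-\Delta f(x)\big).
\]
Summing \eqref{balance} against $f$ gives
\begin{equation}\label{green}
\sum_xf(x)\big(\ind_{A(\eta)}-\eta\big)(x)=\sum_xu_\eta(x)\Delta f(x)+M_\eta(f).
\end{equation}
Whenever an instruction is read for the first time, it is uniform given all those read before. So $M_\eta(f)$ is the final value of a martingale with predictable variance $\sum_xu_\eta(x)\Gamma f(x)$. For two configurations, only the instructions read by exactly one of them matter.

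\begin{lemma}\label{lem-mart}
Let $\eta,\eta'$ and $f$ be deterministic, with $\osc f\le R$. For $a,v>0$,
\[
P\Big(|M_\eta(f)-M_{\eta'}(f)|\ge a,\ \sum_x|u_\eta-u_{\eta'}|(x)\,\Gamma f(x)\le v\Big)\le4\exp\Big(-\frac{a^2}{8(v+aR)}\Big).
\]
\end{lemma}

\begin{proof}
Write $M_\eta(f)-M_{\eta'}(f)=M^+-M^-$, where $M^+$ collects the terms with $u_{\eta'}(x)<j\le u_\eta(x)$ and $M^-$ those with $u_\eta(x)<j\le u_{\eta'}(x)$. First build $A(\eta')$. Then build $A(\eta)$ afresh from the same stacks. The terms of $M^+$ correspond to the instructions first revealed in the second stage. In the order of their appearance they form a martingale, with increments at most $2R$ and predictable variance $\sum_x(u_\eta-u_{\eta'})^+\Gamma f$. Freedman's inequality \cite{Fr} states that a martingale with increments bounded by $b$ reaches level $a'$ while its predictable variance is at most $v$ with probability at most $\exp(-a'^2/(2v+2a'b))$. Apply it with $a'=a/2$ to $\pm M^+$ and, exchanging $\eta$ and $\eta'$, to $\pm M^-$.
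\end{proof}

\subsection{On Green's function}
Let $g$ be the Green function of the walk if $d\ge3$, and minus its potential kernel if $d=2$, so that $\Delta g=-\ind_0$. By \cite[Theorems 4.3.1 and 4.4.4]{LL}, there is a radial function $\hat g$ with
\begin{equation}\label{g}
g(x)=\hat g(x)+O(\|x\|^{-d}),\qquad\nabla\hat g(x)=-\frac2\omega\,\frac x{\|x\|^d}.
\end{equation}
Let $G_R(x)$ be the mean number of visits to $x$ of a walk started at $0$, before it leaves $\B(0,R)$. By symmetry and optional stopping, $G_R(x)$ equals $g(x)$ minus the mean of $g$ at the exit point of a walk started at $x$. Therefore
\begin{equation}\label{GR}
G_R(x)=\frac2\omega\int_{\|x\|}^Rs^{1-d}\,ds+O(\|x\|^{1-d})\qquad\text{for }0<\|x\|<R .
\end{equation}

\subsection{On the spherical shape}
Our only input on the shape of the cluster is the following.

\begin{theorem}[{\cite[Theorem 1]{JLS1}, \cite[Theorem 1]{JLS2}; see also \cite{AG2}}]\label{thm-shape}
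Let $e(r)=\log r$ if $d=2$ and $e(r)=\sqrt{\log r}$ if $d\ge3$. For each $\gamma$ there is $a$ such that for all large $r$,
\[
P\big(\B(0,r-a\,e(r))\subset A^0_r\subset\B(0,r+a\,e(r))\big)\ge1-r^{-\gamma}.
\]
\end{theorem}

Let $n=\|z\|$ and $h=h(n)$. The cluster changes $O(n^d)$ times before time $2n$. Hence w.o.p.
\begin{equation}\label{shape}
\B(z,r-h)\subset A^z_r\subset\B(z,r+h)\qquad\text{for all }r\in[n/4,2n].
\end{equation}
In Appendix~\ref{app-apriori} we deduce an estimate on the odometer. Put $D(x)=(n-\|x-z\|)^+$, and note that $D(x)\le\|x\|$.

\begin{lemma}\label{lem-apriori}
There is a deterministic function $U=dD^2+O(D^3/n)$ on $\{x:\|x-z\|\ge n/2\}$ such that w.o.p., for all $t\in J_z$,
\begin{gather}
u^z_t(x)=U(x)+O^*(1+D(x))\qquad\text{whenever }\|x-z\|\ge n/2,\label{ap1}\\
\sum_xu^z_t(x)=O^*(n^{d+2}),\qquad\sum_x|u^z_t-u^z_n|(x)=O^*(n^{d+1}).\label{ap2}
\end{gather}
\end{lemma}

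\section{Comparing two clusters}\label{sec-compare}

In this section we prove Lemma~\ref{lem-compare}. Write $u=u_\eta$, $u'=u_{\eta'}$, $w=u-u'$, and set
\[
r=\ell^{3/4},\qquad m=r/K .
\]
For $\ell$ large we have $m\ge4K$ and $m>\ell^{1/2}$. If both configurations are flat, then $|w|\le2K\ell$ on $\B(0,3\ell)$, and within this ball the two clusters differ only where $|\rho|<K$.

\subsection{The difference is almost linear}
We claim that, outside an event of probability $e^{-cK}$, if $\eta$ and $\eta'$ are flat then
\begin{equation}\label{linear}
\big|w(y)-2d\,\rho(y)\big(\cH(\eta)-\cH(\eta')\big)\big|\le CK^2\ell^{1/2}\qquad\text{for all }y\in\B(0,2r)\text{ with }\rho(y)\ge m .
\end{equation}
Fix such a site $y$. Let $y^*$ be a lattice point closest to the mirror image $\bar y=y+2\rho(y)\theta$, and let
\[
f_y(x)=g(x-y)-g(x-y^*).
\]
Flatness gives $w(y^*)=0$. By \eqref{commutator}, $\Delta(\chi f_y)=-\ind_y+\ind_{y^*}+\cC f_y$. Apply \eqref{green} to $\chi f_y$ for both configurations and subtract:
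\begin{equation}\label{three}
w(y)=\sum_xw\,\cC f_y-\sum_x\chi f_y\big(\ind_{A(\eta)}-\ind_{A(\eta')}\big)+\big(M_\eta-M_{\eta'}\big)(\chi f_y).
\end{equation}
We estimate the three terms in turn.

\subsubsection{The main term}
We have $y^*-y=2\rho(y)\theta+O(1)$, and $\theta\cdot\nabla\hat g=d\,p$ by \eqref{g}. Let $R_y=f_y-2d\rho(y)p$. Taylor's formula and $r^2\ge\ell$ show that for $\ell/2\le\|x\|\le3\ell$,
\[
|R_y(x)|\le Cr^2\ell^{-d},\qquad\osc R_y(x)\le Cr^2\ell^{-d-1}.
\]
By \eqref{commutator}, $|\cC R_y|\le Cr^2\ell^{-d-2}$, and this function is supported on $O(\ell^d)$ sites. The first term of \eqref{three} is thus
\[
2d\rho(y)\big(\cH(\eta)-\cH(\eta')\big)+O(Kr^2/\ell),\qquad\text{where } Kr^2/\ell=K\ell^{1/2}.
\]

\subsubsection{The boundary layer}
The function $\hat g(\cdot-y)-\hat g(\cdot-\bar y)$ vanishes on $\{\rho=0\}$. On the layer $\{|\rho|<K\}$, the distances to $y$, $\bar y$ and $y^*$ are comparable, since $\rho(y)\ge4K$. So \eqref{g} gives $|f_y(x)|\le CK\|x-y\|^{1-d}$ on the layer. At most $CKs^{d-1}$ sites of the layer lie within distance $s$ of $y$. The second term of \eqref{three} is therefore $O(K^2\log\ell)$.

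\subsubsection{The noise}
By \eqref{g} and the bound $|f_y|\le Cr\ell^{1-d}$ on $\{\ell/2\le\|x\|\le3\ell\}$,
\[
\osc(\chi f_y)(x)\le C(1+\|x-y\|)^{1-d}+C(1+\|x-y^*\|)^{1-d},
\]
and the left side vanishes off $\B(0,3\ell)$. Flatness then yields $\sum_x|w|\,\Gamma(\chi f_y)\le CK\ell\log\ell$. We apply Lemma~\ref{lem-mart} with $a=K^2\ell^{1/2}$. The probability that both configurations are flat and the third term exceeds $a$ in absolute value is at most $4e^{-cK^2}$. Since $K\ge(\log\ell)^2$, a union bound over $y$ proves \eqref{linear}.

\subsection{Discrepancies do not cross a thin slab}
Assume that both configurations are flat, that \eqref{linear} holds, and that $\cH(\eta)\ge\cH(\eta')+K^4\ell^{-1/4}$. As $mK^4\ell^{-1/4}=K^3\ell^{1/2}$, we get $w(y)\ge0$ at all the sites covered by \eqref{linear}, provided $\ell_0$ is large. Consider the slab
\[
\cS=\{x\in\B(0,r):|\rho(x)|<m\},
\]
and call \emph{rim} the set of $x\in\partial\cS$ with $\|x\|\ge r$. At any other site of $\partial\cS$, either $\rho\ge m$ and $w\ge0$, or $\rho\le-m$ and $u'=0$. Hence
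\begin{equation}\label{rim}
u'\le u+2K\ell\ \text{ on the rim},\qquad u'\le u\ \text{ on the rest of }\partial\cS .
\end{equation}

We now define a function $v$, without reference to $\eta'$ or to the above assumptions. Build $A(\eta)$. Then, from each site of the rim, release $\lceil2K\ell\rceil$ extra explorers, one at a time. Each makes a first jump using the next unread instruction at its starting site. After that it follows the usual rule, except that it is removed as soon as it stands outside $\cS$. Let $v$ be the total number of instructions read at each site, including those counted by $u$.

At the end each site of $\cS$ holds at most one explorer, and $\eta=\eta'=0$ on $\cS$. So $\eta'+I_v-v\le1$ on $\cS$. If \eqref{rim} holds, then $v\ge u'$ on $\partial\cS$, and Lemma~\ref{lem-lap} gives $v\ge u'$ on $\cS$. Since $\B(0,\ell^{1/2})\subset\cS$, it remains to show that $v=u$ on $\B(0,\ell^{1/2})$ with high probability.

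This equality holds unless an extra explorer reaches $\B(0,\ell^{1/2})$. These explorers read only fresh instructions, so each follows a simple random walk. From any site of $\cS$, a walk leaves $\cS$ before moving a distance $4m$ with probability at least $c$. By the strong Markov property, it travels a distance $r/2$ inside $\cS$ with probability at most $Ce^{-cr/m}=Ce^{-cK}$. There are at most $CK\ell r^d$ extra explorers, and $K\ge(\log\ell)^2$. A union bound completes the proof of Lemma~\ref{lem-compare}.\qed

\section{The height of a point source}\label{sec-height}

In this section we prove Lemma~\ref{lem-height}. We work on the event of \eqref{shape} and Lemma~\ref{lem-apriori}, and write $u_t=u^z_t$. For $t\in J_z$ the cluster lies in $\B(0,3n)$.

\subsection{Flatness}
For $\|x\|\le3\ell$,
\[
n-\|x-z\|=\rho(x)+O\big(\ell^2/n+\ell\,\|\theta(z)-\theta\|\big)=\rho(x)+O(1).
\]
The first two conditions in \eqref{flat} now follow from \eqref{shape}, and the third from \eqref{ap1}, if $C_1$ is large enough.

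\subsection{A test function}
The Poisson kernel of $B(z,n)$ with pole at the origin is
\begin{equation}\label{pz}
p_z(x)=\frac{n^2-\|x-z\|^2}{d\omega n\|x\|^d}=\frac1{d\omega}\Big(\frac{-2\,\theta(z)\cdot x}{\|x\|^d}-\frac{\|x\|^{2-d}}n\Big).
\end{equation}
It is harmonic on $\R^d\setminus\{0\}$, and it is positive exactly on $B(z,n)$. We define
\begin{equation}\label{tau}
q=(1-\chi)p_z,\qquad\tau_z=M_{N(n)\ind_z}(q).
\end{equation}
The function $q$ vanishes on $B(0,\ell)$, and $\osc q\le C\ell^{-d}$ everywhere. For $\|x\|\le4n$ and $k\le4$, we have $|\nabla^kq(x)|\le C\|x\|^{1-d-k}$. For $\ell\le\|x\|\le3n$, Taylor's formula gives $\Delta p_z(x)=O(\|x\|^{-d-3})$. Since $\Delta q=(1-\chi)\Delta p_z-\cC p_z$, identity \eqref{green} reads
\begin{equation}\label{h1}
\sum_xu_t\,\cC p_z=N(t)q(z)-\sum_{x\in A^z_t}q(x)+M_{N(t)\ind_z}(q)+\sum_xu_t(1-\chi)\Delta p_z .
\end{equation}

By \eqref{ap1}, $u_t(x)=O^*(\|x\|^2)$ when $\|x-z\|\ge n/2$ and $x\neq0$. On the remaining sites $\|x\|>n/2$, and we use \eqref{ap2}. The last sum in \eqref{h1} is thus $O^*(1/\ell)$.

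For $0<\|x\|\le3\ell$, our assumptions on $\theta$ and $\ell$ give
\begin{equation}\label{pzp}
|p_z-p|(x)\le C\ell^{-2}\|x\|^{1-d},\qquad|\nabla(p_z-p)|(x)\le C\ell^{-2}\|x\|^{-d}.
\end{equation}
Hence $|\cC p_z-\cC p|\le C\ell^{-d-3}$, and we may replace $\cC p_z$ by $\cC p$ in \eqref{h1} at a cost $O^*(1/\ell)$.

\subsection{The mean value property}
The cluster differs from $B(z,n)$ only within distance $4h+1$ of the sphere $\partial B(z,n)$. In a layer of width $O(h)$ around this sphere, \eqref{pz} gives $|q(x)|\le Ch\|x\|^{-d}$. The sum and the integral of $|q|$ over the layer are therefore $O(h^2/\ell)$. On the unit cube centered at a site $x$, the mean of $q$ differs from $q(x)$ by $O(\|x\|^{-d-1})$, and by zero if $\|x\|<\ell/2$. These errors add up to $O(1/\ell)$. Consequently
\[
\sum_{x\in A^z_t}q(x)=\int_{B(z,n)}q+O^*(1/\ell).
\]
The function $p_z$ is harmonic and integrable in $B(z,n)$, so its integral there is $\omega n^dp_z(z)$. Also $q(z)=p_z(z)=1/(d\omega n^{d-1})$. Using \eqref{pzp} in the last step, we obtain
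\begin{align*}
N(t)q(z)-\sum_{x\in A^z_t}q(x)&=\frac{N(t)-\omega n^d}{d\omega n^{d-1}}+\int\chi\,p_z^++O^*(1/\ell)\\
&=t-n+\int\chi\,p^++O^*(1/\ell).
\end{align*}
Altogether,
\begin{equation}\label{h2}
\cH(N(t)\ind_z)=t-n+M_{N(t)\ind_z}(q)+O^*(1/\ell).
\end{equation}

\subsection{The shift}
For $\|x\|\le3n$ we have $\Gamma q(x)\le C\|x\|^{-2d}$, and $\Gamma q(x)=0$ if $\|x\|<\ell-1$. Lemma~\ref{lem-apriori} gives
\[
\sum_xu_n\,\Gamma q=O^*(\ell^{2-d}),\qquad\sum_x|u_t-u_n|\,\Gamma q=O^*(\ell^{1-d}).
\]
We apply Lemma~\ref{lem-mart} to the pair $(N(n)\ind_z,0)$, and to the polynomially many pairs $(N(t)\ind_z,N(n)\ind_z)$. This shows that w.o.p., for all $t\in J_z$,
\[
\tau_z=O^*(\ell^{1-d/2}),\qquad M_{N(t)\ind_z}(q)-\tau_z=O^*(\ell^{(1-d)/2}).
\]
Together with \eqref{h2}, this is \eqref{height} for $C_1$ large enough.\qed

\section{The limit}\label{sec-limit}

\subsection{Two point sources}
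For an oriented edge $e$ pointing to the origin, let $T_z(e)$ be the first time at which an explorer from $z$ has crossed $e$, and set
\[
b_z(e)=\min\{1,\,T_z(e)-T_z(0)\}\ge0 .
\]
The edge from the parent of the origin is the only one with $b_z(e)=0$. Given $\ell$, we also set
\[
X_z(x)=T_z(x)-\|z\|+\tau_z(\ell).
\]

\begin{proposition}\label{prop-two}
Assume that $\ell\ge\ell_0$, $\ell^3\le\|z'\|\le\|z\|$, $\|\theta(z)-\theta(z')\|\le\ell^{-2}$ and $K:=K(\|z\|)\le\ell^{1/20}$. Let $\eps=2K^4\ell^{-1/4}$. With overwhelming probability in $\|z'\|$, for all $x$ with $\|x\|\le\log_2\ell$ and all edges $e$ pointing to the origin,
\begin{equation}\label{two}
|X_z(x)-X_{z'}(x)|\le\eps,\qquad|b_z(e)-b_{z'}(e)|\le2\eps .
\end{equation}
\end{proposition}

\begin{proof}
Take $\theta=\theta(z)$. We apply Lemma~\ref{lem-height} to both sources, and Lemma~\ref{lem-compare} to all pairs $(N(t)\ind_z,N(t')\ind_{z'})$ with $t\in J_z$ and $t'\in J_{z'}$. There are $O(\|z\|^{2d})$ pairs, and $K\ge(\log\|z\|)^2$. So w.o.p., for all such $t,t'$,
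\begin{equation}\label{order}
t-\|z\|+\tau_z\ge t'-\|z'\|+\tau_{z'}+\eps\quad\Longrightarrow\quad u^z_t\ge u^{z'}_{t'}\ \text{ on }\B(0,\ell^{1/2}),
\end{equation}
and the same holds with the sources exchanged. By \eqref{shape}, the absorption times of the sites $x$ under consideration lie in $J_z$ and $J_{z'}$, at distance more than $1$ from the endpoints.

Suppose that $X_z(x)>X_{z'}(x)+\eps$. Then \eqref{order} applies with $t'=T_{z'}(x)$ and some $t<T_z(x)$. Being occupied is an increasing function of the odometer at the neighbors. Hence $x\in A^z_t$, a contradiction. By symmetry, the first bound follows.

Suppose next that $b_z(e)>b_{z'}(e)+2\eps$. Take $t'=T_{z'}(e)$ and $t=T_z(0)+b_{z'}(e)+2\eps<T_z(e)$. The first bound, at $x=0$, shows that \eqref{order} applies. Then the instruction that leads across $e$ has been read by time $t$, again a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}
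Let $Y_z$ be one of the quantities $T_z(x)-T_z(0)$ for a fixed $x$, or $b_z(e)$, or, when $d\ge3$, $T_z(0)-\|z\|$. Let $Z_k=\{z:8^k\le\|z\|\le8^{k+2}\}$, and let $E_k$ be the event that
\[
|Y_z-Y_{z'}|\le2^{-k/5}\qquad\text{for all }z,z'\in Z_k\text{ with }\|\theta(z)-\theta(z')\|\le4^{-k}.
\]
Apply Proposition~\ref{prop-two} with $\ell=2^k$, so that $K=O(k^{C_1})$. The shifts $\tau_z$ cancel in $T_z(x)-T_z(0)$, and they are at most $K\ell^{-1/2}$ when $d\ge3$. A union bound over pairs shows that $E_k$ holds w.o.p. in $8^k$. Almost surely, $E_k$ holds for all large $k$.

Let $z_k(\theta)$ be a lattice point closest to $-2\cdot8^k\theta$. For $k$ large, $z_k(\theta)$ and $z_{k+1}(\theta)$ belong to $Z_k$, and their directions are within $C8^{-k}$ of $\theta$. So for $k$ large, on $\bigcap_{j\ge k}E_j$, the sequence $Y_{z_j(\theta)}$ converges for every $\theta$ to a limit $Y_\theta$, and
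\[
|Y_{z_j(\theta)}-Y_\theta|\le C2^{-j/5}\qquad\text{for }j\ge k .
\]
On the same event, comparing $z$ with $z_j(\theta(z))$, and $z_j(\theta)$ with $z_j(\theta')$, gives for $j\ge k$
\begin{align}
|Y_z-Y_{\theta(z)}|&\le C2^{-j/5}&&\text{if }z\in Z_j,\label{c1}\\
|Y_\theta-Y_{\theta'}|&\le C2^{-j/5}&&\text{if }\|\theta-\theta'\|\le4^{-j-1}.\label{c2}
\end{align}
Thus, almost surely, $\theta\mapsto Y_\theta$ is H\"older continuous, and $Y_z\to Y_\theta$ whenever $\|z\|\to\infty$ and $\theta(z)\to\theta$. Given $n$, choose $k$ with $8^{k+1}\le n<8^{k+2}$. Then $n^{-2/3}\le4^{-k-1}$ and $2^{-k/5}\le Cn^{-1/15}$. By \eqref{c1} and \eqref{c2}, w.o.p. in $n$,
\begin{equation}\label{rateY}
|Y_z-Y_\theta|\le n^{-1/16}\qquad\text{whenever }\|z\|\ge n\text{ and }\|\theta(z)-\theta\|\le n^{-2/3}.
\end{equation}
This proves the theorem at the origin. Other base points follow by translation.\qed

\subsection{Ties are unlikely}
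We write $b_\theta(e)$ for the limit of $b_z(e)$.

\begin{lemma}\label{lem-ties}
Fix $x\ne0$. There is $C=C(x,d)$ such that for all $\theta$, $s\in\R$ and $0<\delta<1/2$, each of the following events has probability at most $C\delta\log^2(1/\delta)$:
\begin{itemize}
\item $|\beta_\theta(0,x)|\le\delta$;
\item $b_\theta(e)\le\delta$ for two distinct edges $e$ pointing to the origin;
\item $|L_\theta(0)-s|\le\delta$, when $d\ge3$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $\delta$ is small. Let $n=\delta^{-16}$, let $z$ be a lattice point closest to $-2n\theta$, and let $h=h(\|z\|)$. By \eqref{rateY}, w.o.p. each event implies the corresponding one for the source $z$, with $2\delta$ in place of $\delta$. Then some site $y\in\{0,x\}$ is visited by an explorer released during $(\sigma,\sigma+5\delta]$, where $\sigma$ is one of the stopping times $T_z(0)$, $T_z(x)$ or $\|z\|+s-3\delta$. By \eqref{shape}, w.o.p. this requires that $\sigma\in J_z$ and that the visit occur before the explorer leaves $\B(z,\|z\|+5h)$.

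On $\{\sigma\in J_z\}$, at most $C\delta n^{d-1}$ explorers are released during the interval. Given the past, each makes such a visit with probability at most $G_{\|z\|+5h}(y-z)\le Chn^{1-d}$, by \eqref{GR}. The total is at most $C\delta h\le C\delta\log^2(1/\delta)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-local}}
(i) Fix $\theta$. By Lemma~\ref{lem-ties} and translation, almost surely $\beta_\theta(x,y)\ne0$ for all $x\ne y$. So the sign of $T_z(y)-T_z(x)$ is eventually constant. Since $\min_eb_z(e)=0$ for every $z\neq0$, some edge has $b_\theta(e)=0$, and by Lemma~\ref{lem-ties} it is almost surely unique. For the other edges $b_z(e)$ is eventually positive. Hence the parent of the origin is eventually constant, and by translation so is the parent of each site. A parent precedes its child in the limiting order, so the limiting graph has no cycle.

Now let $n=\|z\|$. If \eqref{rate} holds for all $x\in W$, the two sets in \eqref{loc1} can differ only if $|\beta_\theta(0,y)|\le n^{-1/16}$ for some $y\in W\setminus\{0\}$. Lemma~\ref{lem-ties} gives \eqref{loc1}.

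(ii) The absence of atoms is contained in Lemma~\ref{lem-ties}. Take $z$ closest to $-2n\theta$. By Theorem~\ref{thm-shape} with $\gamma=1$, we have $|T_z(0)-\|z\||\le C\sqrt{\log n}$ with probability at least $1-C/n$. With \eqref{rate}, this gives $P(|L_\theta(0)|>C\sqrt{\log n}+1)\le C/n$ for all large $n$, which is the Gaussian tail.

Next let $z,\theta$ be as in the statement, and $n=\|z\|$. By \eqref{rate} and \eqref{coboundary}, w.o.p.
\[
\big|T_z(y)-n-\theta\cdot y-L_\theta(y)\big|\le2n^{-1/16}\qquad\text{for all }y\in W .
\]
The sets in \eqref{loc2} can then differ only if some $L_\theta(y)$, $y\in W$, lies within $2n^{-1/16}$ of $t-n-\theta\cdot y$. Lemma~\ref{lem-ties} gives \eqref{loc2}.

Finally, \eqref{rate} with source $-x$, translated by $x$, shows that \eqref{global} holds w.o.p. in $\|x\|$. We conclude by the Borel--Cantelli lemma.\qed

\subsection{Other sources}
Every flat cluster, whatever its sources, is locally an approximate sublevel set of $\beta_\theta(0,\cdot)$.

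\begin{proposition}\label{prop-univ}
Fix a finite set $W$. Let $\theta\in\SS$, and let $\eta$ be a deterministic finite configuration vanishing on $\B(0,3\ell)$. With overwhelming probability in $\ell$, uniformly in $\eta$ and $\theta$, if $\eta$ is $\ell^{1/20}$-flat then
\[
\beta_\theta(0,x)\le\beta_\theta(0,y)+4\ell^{-1/20}\qquad\text{for all }x\in W\cap A(\eta)\text{ and }y\in W\setminus A(\eta).
\]
\end{proposition}

\begin{proof}
Let $K=\ell^{1/20}$ and $\eps=K^4\ell^{-1/4}=\ell^{-1/20}$, and let $z$ be closest to $-2\ell^3\theta$. We apply Lemma~\ref{lem-height} to $z$, and Lemma~\ref{lem-compare} to $\eta$ and each $N(t)\ind_z$, $t\in J_z$, in both orders. Suppose that $T_z(x)>T_z(y)+3\eps$, and put $t=T_z(y)$. The heights of $N(t)\ind_z$ and $N(t+3\eps)\ind_z$ differ by at least $2\eps$. So $\cH(\eta)$ is at least $\eps$ above the first, or at least $\eps$ below the second. In the first case $y\in A(\eta)$, and in the second $x\notin A(\eta)$. Both are excluded, so $T_z(x)\le T_z(y)+3\eps$. We conclude by \eqref{rate} with $n=\ell^3$.
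\end{proof}

\section{Roughness in dimension two}\label{sec-plane}

In this section we prove Theorem~\ref{thm-plane}. We use the martingale central limit theorem \cite[Corollary 3.1]{HH} in the following form. If the increments of a sequence of martingales tend to zero uniformly, and their total predictable variances converge in probability to a constant $\sigma^2$, then their final values converge in law to $\mathcal N(0,\sigma^2)$. The symbol $O_P(1)$ stands for a tight family of random variables.

\subsection{One site}
Let $n=\|z\|$ and $\ell=K(2n)^{20}$, which is a power of $\log(2n)$. Let $z'$ be closest to $-2\ell^3\theta(z)$. By \eqref{shape} and \eqref{height}, with probability tending to one, $|X_{z'}(0)|$ is at most a power of $\log\ell$. Proposition~\ref{prop-two} then shows that with probability tending to one,
\begin{equation}\label{clt1}
T_z(0)-\|z\|=-\tau_z+O\big((\log\log n)^C\big).
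\end{equation}
By \eqref{tau}, $\tau_z$ is the final value of a martingale with bounded increments and predictable variance $V=\sum_yu(y)\Gamma q(y)$, where $u=u^z_n$.

Take $\rho(y)=-\theta(z)\cdot y$. By \eqref{ap1} and the choice of $\ell$, w.o.p., for $\ell-1\le\|y\|\le n/4$,
\begin{equation}\label{clt2}
u(y)=2\rho^+(y)^2+O\big(K(n)\|y\|+\|y\|^3/n\big)\le C\|y\|^2 .
\end{equation}
In the plane, \eqref{pz} gives $\|\nabla p_z(y)\|=1/(\pi\|y\|^2)$. Hence for $\|y\|\ge3\ell$,
\begin{equation}\label{clt3}
\Gamma q(y)=\frac1{2\pi^2\|y\|^4}+O(\|y\|^{-5}).
\end{equation}
The sites with $\|y\|\le3\ell$ contribute $O(1)$ to $V$. On the event \eqref{shape}, each explorer settles before leaving $\B(z,2n)$, which takes a mean time $O(n^2)$. So $n^{-4}\sum_yu(y)=O_P(1)$, and the sites with $\|y\|>n/4$ contribute $O_P(1)$. Therefore
\begin{equation}\label{clt4}
V=\int_{\ell\le\|y\|\le n}\frac{\rho^+(y)^2}{\pi^2\|y\|^4}\,dy+O_P(1)=\frac1{2\pi}\log\frac n\ell+O_P(1).
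\end{equation}
With \eqref{clt1}, this proves the second limit of Theorem~\ref{thm-plane}.

Let $E$ be an event of positive probability which depends on the stacks in a fixed finite set. For $n$ large, $q$ vanishes on this set and on its neighbors. Under $P(\cdot\,|\,E)$ the martingale property, \eqref{clt1} and \eqref{clt4} remain true, so the limit law is the same. Such events are dense among all events, which gives the asymptotic independence.

\subsection{Two sites}
Let $z$ be closest to $-2\|x\|^{20}\theta$, and keep the notation above. Join $0$ to $x$ by a lattice path of at most $2\|x\|$ edges. Apply \eqref{rate} along each edge, with $\|x\|^{20}$ in the role of $n$. Each error is at most $\|x\|^{-5/4}$, and $\|x-z\|-\|z\|=\theta\cdot x+o(1)$. So with probability tending to one,
\[
\beta_\theta(0,x)-\theta\cdot x=\big(T_z(x)-\|x-z\|\big)-\big(T_z(0)-\|z\|\big)+o(1).
\]
Let $\tilde q$, $\tilde u$, $\tilde\tau$ and $\tilde V$ be the analogues of $q$, $u$, $\tau_z$ and $V$ with the origin moved to $x$, for the same $\ell$. In particular $\tilde u=u^z_{\|x-z\|}$. By \eqref{clt1}, the right side above is $\tau_z-\tilde\tau+O((\log\log n)^C)$ with probability tending to one. The variable $\tau_z-\tilde\tau$ is the final value of a martingale with bounded increments and predictable variance
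\begin{equation}\label{clt5}
V+\tilde V-2\sum_y\min(u,\tilde u)(y)\,\Gamma(q,\tilde q)(y).
\end{equation}

We estimate the last sum. Suppose first that $\|y\|\le2\|x\|$. The summand vanishes unless $\|y\|$ and $\|y-x\|$ are both at least $\ell-1$. In that case \eqref{clt2} bounds its absolute value by
\[
C\,\frac{\min(\|y\|,\|y-x\|)^2}{\|y\|^2\|y-x\|^2}\le\frac C{\|x\|^2}.
\]
These sites contribute $O(1)$. Next, for $2\|x\|<\|y\|\le n/8$,
\[
\min(u,\tilde u)(y)=2\rho^+(y)^2+O\big(\|x\|\|y\|+\|y\|^3/n\big),\qquad
\Gamma(q,\tilde q)(y)=\frac{1+O(\|x\|/\|y\|)}{2\pi^2\|y\|^4}.
\]
The remaining sites contribute $O_P(1)$, as before. The sum is thus $\frac1{2\pi}\log(n/\|x\|)+O_P(1)$. By \eqref{clt4}, the variance \eqref{clt5} equals $\frac1\pi\log(\|x\|/\ell)+O_P(1)$. Since $\log\ell=O(\log\log\|x\|)$, the first limit of Theorem~\ref{thm-plane} follows.\qed

\appendix

\section{Proof of Lemma~\ref{lem-apriori}}\label{app-apriori}

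The statement concerns only the law of the trajectories of the explorers. We may therefore assume that the $(k+1)$st explorer follows a walk $S_k$ until it settles, where $S_0,S_1,\ldots$ are independent simple random walks started at $z$. This explorer sees the cluster $A^z_{r_k}$, with $r_k=(k/\omega)^{1/d}$. We work on the event \eqref{shape}.

With overwhelming probability, each of the first $N(2n)$ walks leaves $\B(z,2n)$ within $n^2h$ steps. For $t\in J_z$ we have $N(t)=O(n^d)$ and $|N(t)-N(n)|=O(hn^{d-1})$. This gives \eqref{ap2}.

Now fix $t\in J_z$ and $x$ with $R:=\|x-z\|\ge n/2$. We may assume that $R\le n+4h$, since otherwise $u^z_t(x)=D(x)=0$. Let $V^\pm$ be the sum, over $k<N(t)$, of the number of visits of $S_k$ to $x$ before it leaves $\B(z,r_k\pm h)$. Explorers with $r_k<n/4$ do not reach $x$, and \eqref{shape} applies to the others. Hence
\[
V^-\le u^z_t(x)\le V^+ .
\]
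Only the indices with $r_k>R-h$ contribute, and there are $O((D(x)+h)n^{d-1})$ of them. By \eqref{GR}, each contributes to $E[V^\pm]$ the amount
\[
\frac2\omega\Big(\int_R^{r_k}s^{1-d}\,ds\Big)^++O(hn^{1-d}).
\]
The main term is nondecreasing in $k$. We compare its sum with an integral and use $|t-n|\le3h$ to get $E[V^\pm]=U(x)+O^*(1+D(x))$, where $U(x)=0$ for $R\ge n$ and, for $R<n$,
\[
U(x)=2d\int_R^n r^{d-1}\int_R^rs^{1-d}\,ds\,dr=d\,D(x)^2+O\big(D(x)^3/n\big).
\]

Each term of $V^\pm$ is stochastically dominated by a geometric variable of mean $C\log n$. Truncating all terms at $(\log n)^3$ leaves $V^\pm$ unchanged w.o.p., and changes its mean by $o(1)$. The truncated terms are independent, so Bernstein's inequality shows that w.o.p.
\[
V^\pm-E[V^\pm]=O^*\big(1+E[V^\pm]^{1/2}\big)=O^*(1+D(x)).
\]
A union bound over $x$ and over the values of $N(t)$ gives \eqref{ap1}.\qed

\section{Proof of Corollary~\ref{cor-lln}}

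Let $\varphi(\theta,s)=E[F(A_{\theta,s}\cap W)]$. Since $L_\theta$ is continuous in $\theta$ and has no atom, $\varphi$ is continuous. The Gaussian tail and $F(\varnothing)=F(W)=0$ give $|\varphi(\theta,s)|\le Ce^{-cs^2}$. Here constants may depend on $F$ and $W$.

With overwhelming probability, only the $O(h(t)t^{d-1})$ sites with $|\|x\|-t|\le2h(t)$ contribute to the sum. Let $x$ be such a site, let $\theta=x/\|x\|$, and let $z$ be closest to $x-t^{1/2}\theta$. Apply \eqref{loc2}, translated by $x$, to the two sources $0$ and $z$. With probability $1-O(t^{-1/34})$, the sets $A^0_t$ and $A^z_{\|x-z\|+t-\|x\|}$ agree on $x+W$. The second cluster stays w.o.p. within distance $3t^{1/2}$ of $x$.

So, up to an error $O(t^{-1/34})$ in $L^1$, the term indexed by $x$ is a bounded function of the stacks in $\B(x,3t^{1/2})$, and its mean is $\varphi(x/\|x\|,t-\|x\|)$. The sum of these local functions has variance $O(h(t)t^{d-1}t^{d/2})$, which is $o(t^{2d-2})$ because $d\ge3$. It remains to show that
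\begin{equation}\label{weyl}
t^{1-d}\sum_{x\ne0}f_t(x)\longrightarrow\int_{\SS}\int_\R\varphi\,ds\,d\theta,\qquad\text{where } f_t(x)=\varphi\big(x/\|x\|,\,t-\|x\|\big).
\end{equation}

A shell of unit width and radius $r\geq1$ contains $O(r^{d-1})$ sites. By approximation we may therefore assume that $\varphi$ is smooth and compactly supported. The derivatives of $f_t$ are then bounded uniformly in large $t$, and its support has volume $O(t^{d-1})$. Its Fourier transform satisfies $|\hat f_t(k)|\le Ct^{d-1}\|k\|^{-d-1}$. For fixed $k\ne0$, polar coordinates and the Riemann--Lebesgue lemma give $\hat f_t(k)=o(t^{d-1})$. The Poisson summation formula and dominated convergence yield \eqref{weyl}.\qed

\begin{thebibliography}{99}

\bibitem{AG1} Asselah, A. and Gaudilli\`ere, A. (2013). From logarithmic to subdiffusive polynomial fluctuations for internal DLA and related growth models. \emph{Ann. Probab.} \textbf{41} 1115--1159.

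\bibitem{AG2} Asselah, A. and Gaudilli\`ere, A. (2013). Sublogarithmic fluctuations for internal DLA. \emph{Ann. Probab.} \textbf{41} 1160--1179.

\bibitem{AG3} Asselah, A. and Gaudilli\`ere, A. (2014). Lower bounds on fluctuations for internal DLA. \emph{Probab. Theory Related Fields} \textbf{158} 39--53.

\bibitem{BSY} Bou-Rabee, A., Silvestri, V. and Yadin, A. (2026). Gaussian fluctuations for internal DLA on cylinders. arXiv:2604.21142.

\bibitem{Caf} Caffarelli, L. A. (1989). A Harnack inequality approach to the regularity of free boundaries. II. Flat free boundaries are Lipschitz. \emph{Comm. Pure Appl. Math.} \textbf{42} 55--78.

\bibitem{CCR} Chenavier, N., Coupier, D. and Rousselle, A. (2023). The bi-dimensional directed IDLA forest. \emph{Ann. Appl. Probab.} \textbf{33} 2247--2290.

\bibitem{DF} Diaconis, P. and Fulton, W. (1991). A growth model, a game, an algebra, Lagrange inversion, and characteristic classes. \emph{Rend. Sem. Mat. Univ. Politec. Torino} \textbf{49} 95--119.

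\bibitem{Fr} Freedman, D. A. (1975). On tail probabilities for martingales. \emph{Ann. Probab.} \textbf{3} 100--118.

\bibitem{FL} Friedrich, T. and Levine, L. (2013). Fast simulation of large-scale growth models. \emph{Random Structures Algorithms} \textbf{42} 185--213.

\bibitem{HH} Hall, P. and Heyde, C. C. (1980). \emph{Martingale Limit Theory and Its Application}. Academic Press.

\bibitem{JRS} Janjigian, C., Rassoul-Agha, F. and Sepp\"al\"ainen, T. (2023). Geometry of geodesics through Busemann measures in directed last-passage percolation. \emph{J. Eur. Math. Soc.} \textbf{25} 2573--2639.

\bibitem{JLS1} Jerison, D., Levine, L. and Sheffield, S. (2012). Logarithmic fluctuations for internal DLA. \emph{J. Amer. Math. Soc.} \textbf{25} 271--301.

\bibitem{JLS2} Jerison, D., Levine, L. and Sheffield, S. (2013). Internal DLA in higher dimensions. \emph{Electron. J. Probab.} \textbf{18} no.~98.

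\bibitem{JLS3} Jerison, D., Levine, L. and Sheffield, S. (2014). Internal DLA and the Gaussian free field. \emph{Duke Math. J.} \textbf{163} 267--308.

\bibitem{Law} Lawler, G. F. (1995). Subdiffusive fluctuations for internal diffusion limited aggregation. \emph{Ann. Probab.} \textbf{23} 71--86.

\bibitem{LBG} Lawler, G. F., Bramson, M. and Griffeath, D. (1992). Internal diffusion limited aggregation. \emph{Ann. Probab.} \textbf{20} 2117--2140.

\bibitem{LL} Lawler, G. F. and Limic, V. (2010). \emph{Random Walk: A Modern Introduction}. Cambridge Univ. Press.

\bibitem{LS} Levine, L. and Silvestri, V. (2019). How long does it take for internal DLA to forget its initial profile? \emph{Probab. Theory Related Fields} \textbf{174} 1219--1271.

\bibitem{MD} Meakin, P. and Deutch, J. M. (1986). The formation of surfaces by diffusion limited annihilation. \emph{J. Chem. Phys.} \textbf{85} 2320--2325.

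\bibitem{New} Newman, C. M. (1995). A surface view of first-passage percolation. In \emph{Proceedings of the International Congress of Mathematicians (Z\"urich, 1994)} 1017--1023. Birkh\"auser.

\end{thebibliography}
\end{document}
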